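\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}

\newcommand{\R}{\mathbb R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}

\title{A Wiener criterion for non-stationary Bellman--Isaacs equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper identifies the boundary points at which a fully nonlinear, uniformly parabolic equation of order $\alpha\in(0,2]$ takes its Dirichlet data. The domain is an arbitrary bounded open subset of space-time, and the operator need not be convex or homogeneous. The answer is a Wiener test, whose $j$th term measures the complement of the domain in the $j$th of a sequence of time slabs. For nonlocal equations the slabs are dyadic. For second order equations the test holds once the ratio of consecutive times is a large power of $\log j$. It fails for small powers, and in particular for dyadic slabs. The main tool is a Harnack inequality for pairs of functions, which replaces the subadditivity of hitting probabilities. As an application, we obtain a necessary and sufficient condition for the solvability of the Dirichlet problem, and explicit integral tests in the nonlocal case.
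\end{abstract}

\section{Introduction}\label{sec:intro}

This paper is concerned with the Dirichlet problem
\begin{equation}\label{eq:pde}
-\partial_t u-Iu=\ell \ \hbox{ on } O,\qquad u=g \ \hbox{ on } O^c,
\end{equation}
where $O$ is any bounded open subset of $\R\times\R^d$ and $I$ is a nonlinear, uniformly elliptic operator of order $\alpha\in(0,2]$ (see Assumption \ref{ass}). The model is an Isaacs operator
$$Iu=\inf_{\xi}\sup_{\zeta}\{L^{\xi\zeta}u+f^{\xi\zeta}\},$$
in which each $L^{\xi\zeta}$ generates a diffusion ($\alpha=2$) or a stable-like jump process ($\alpha<2$). Then \eqref{eq:pde} is the dynamic programming equation of a control problem, or of a game, that ends when $(t,X_t)$ leaves $O$. We ask at which points of $\partial O$ the boundary condition survives.

For a linear Feller generator, Han, Song and Wang \cite{HSW} showed that the Feynman--Kac functional keeps every boundary datum exactly at the points that are regular for the process. They then turned to a non-stationary Hamilton--Jacobi--Bellman (HJB) equation with a fractional Laplacian. There, Perron's method needs a subsolution and a supersolution that both match the data. As they point out, the existence of such a pair is the question left open in Example 4.6 of \cite{CIL}, and they construct one on cylinders with an exterior cone condition. Other results on the boundary condition for nonlocal Bellman equations, such as \cite{BCI,BS,GMS}, also impose geometric conditions on the domain.

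For linear equations, the exact answer is a series test of the kind found by Wiener \cite{Wie}; see \cite{Bau} for elliptic operators in non-divergence form. For the heat equation such tests are due to Landis \cite{Lan} and to Evans and Gariepy \cite{EG}. They were extended to other linear parabolic operators in \cite{FGL,TU} and recently in \cite{Gar,JKL}, always by means of a fundamental solution. Among nonlinear equations, Wiener criteria are known for stationary nonlocal equations of variational type \cite{KLL} and for the $p$-parabolic equation \cite{AP}. Lee and Lee \cite{LL} introduced a capacity and Wiener-type conditions for stationary fully nonlinear equations of second order. We know of no necessary and sufficient test in the literature for fully nonlinear uniformly parabolic equations, local or nonlocal, even for Pucci's operators.

Theorem \ref{t:main} gives such a test. Its terms are values of capacitary potentials of time slabs, in the spirit of \cite{Lan,TU}. As in \cite{AP}, an operator that is not homogeneous must be tested at every obstacle height. The difficulty is that these potentials are not subadditive, not even up to a constant when $\alpha=2$. This affects the answer as well as the proof. Theorem \ref{t:sharp} shows that for $\alpha=2$ the dyadic test is false, and that the slab widths in Theorem \ref{t:main} are optimal up to the value of one exponent.

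In place of subadditivity we use the following principle (Proposition \ref{p:pair}). If a subsolution of the maximal equation lies below a supersolution of the minimal equation during one slab, then at all earlier times it lies below a supersolution of the \emph{maximal} equation, whose size is controlled. Supersolutions of the maximal equation can be added. Applied to a single solution, the principle is a Harnack inequality without time lag, related to those of \cite{LW} when $\alpha<2$ and to the inequality with a power in \cite{FYW} when $\alpha=2$.

Section \ref{sec:setup} contains the definitions and the two theorems. Theorem \ref{t:main} is proved in Section \ref{sec:proof}. Section \ref{sec:app} gives applications and the proof of Theorem \ref{t:sharp}. A short summary follows, and two technical proofs are placed in the appendix.

\section{Problem setup and definitions}\label{sec:setup}

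We begin with an example that shows why the linear arguments are unavailable. We then fix the class of operators and the notion of a regular point, and state the results.

\subsection{An example}\label{sec:example}

Let $d=2$, and let $I_0u$ be the median of three linear expressions:
\begin{equation}\label{eq:med}
I_0u=\operatorname{med}\{u_{11}+u_{22},\ 7u_{11}+u_{22},\ u_{11}+7u_{22}\}.
\end{equation}
This is an odd, homogeneous Isaacs operator. It agrees with $\Delta$ on functions that depend on only one of the space variables. For $b>0$, the functions
\begin{equation}\label{eq:phi}
\phi_1=e^{bx_1-b^2t},\qquad \phi_2=e^{bx_2-b^2t},\qquad \phi_0=e^{b(x_1+x_2)/2-2b^2t}
\end{equation}
solve $-\partial_tu-I_0u=0$ and equal $1$ at the origin. At time $t=1$, however,
$$\max\{\phi_1,\phi_2\}\ge\sqrt{\phi_1\phi_2}=e^{b^2}\phi_0 .$$
So each of the terminal rewards $\phi_1$ and $\phi_2$ is worth $1$ at the origin, while their maximum is worth at least $e^{b^2}$. For a linear equation it would be worth at most $2$.

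\subsection{Setup}

We write $z=(t,x)$. Fix $\alpha\in(0,2]$, $0<\kappa\le\Lambda$ and $\beta\ge0$, with $\beta=0$ if $\alpha<1$. Let $\cM^+\phi$ and $\cM^-\phi$ be the supremum and the infimum of $L\phi$ over all operators
\begin{align*}
L\phi(x)&=b\cdot\nabla\phi(x)+\operatorname{tr}(\Sigma\,\nabla^2\phi(x)) &&\hbox{if }\alpha=2,\\
L\phi(x)&=b\cdot\nabla\phi(x)+\int_{\R^d}\big(\phi(x+y)+\phi(x-y)-2\phi(x)\big)\frac{k(y)\,dy}{|y|^{d+\alpha}} &&\hbox{if }\alpha<2.
\end{align*}
Here $|b|\le\beta$, $\Sigma$ is symmetric with eigenvalues in $[\kappa,\Lambda]$, and $\kappa\le k\le\Lambda$. Put
$$\cP=-\partial_t-I,\qquad \cP^\pm=-\partial_t-\cM^\pm .$$
Let $C^{1,2}_b$ be the space of functions on $\R^{1+d}$ for which $\phi,\partial_t\phi,\nabla\phi,\nabla^2\phi$ are bounded and continuous. Inequalities for non-smooth functions are meant in the viscosity sense, recalled in Section \ref{sec:def}.

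\begin{assumption}\label{ass}
\begin{enumerate}
\item $I$ maps $C_b^{1,2}$ to continuous functions, $I0=0$, and
$$\cM^-(\phi-\psi)\le I\phi-I\psi\le\cM^+(\phi-\psi)\quad\hbox{for all }\phi,\psi\in C_b^{1,2}.$$
\item If $\cP u\le f_1$ and $\cP v\ge f_2$ on an open set, with $f_1,f_2$ continuous, then $\cP^+(u-v)\le f_1-f_2$ there.
\item $O\subset\R^{1+d}$ is bounded and open, and $\ell,g$ are bounded and continuous on $\R^{1+d}$.
\end{enumerate}
\end{assumption}

Item 2 is the usual form of the comparison principle. It follows from item 1 whenever $I$ commutes with translations; see \cite{CIL} for $\alpha=2$ and \cite{CS09,CD14,CD16} for $\alpha<2$. For $\alpha=2$, the doubling argument of \cite{CIL} also gives it for Isaacs operators with uniformly Lipschitz coefficients. The dual operator $\tilde I\phi=-I(-\phi)$ satisfies Assumption \ref{ass} whenever $I$ does.

A constant is \emph{universal} if it depends only on $d,\alpha,\kappa,\Lambda,\beta$. The letters $c,C$ denote positive universal constants unless we say otherwise. Blowing up by $(t,x)\mapsto(st,s^{1/\alpha}x)$ with $s\le1$ preserves the inequalities $\cP^+h\le0$ and $\cP^-v\ge0$, because the drift bound does not increase. We set
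$$Q_s=[-s,s]\times\bar B_{s^{1/\alpha}} .$$
We also fix a smooth $\chi:\R^d\to[0,1]$ with $\chi=0$ on $B_{1/2}$ and $\chi=1$ outside $B_1$, and a universal $C_0\ge1$ such that
\begin{equation}\label{eq:chi}
\cM^+[\chi(\cdot/r)]\le C_0r^{-\alpha}\quad\hbox{for } 0<r\le1.
\end{equation}

\subsection{Dirichlet problems and viscosity solutions}\label{sec:def}

Let $u$ be bounded and upper semicontinuous (USC) on a strip $J\times\R^d$, where $J$ is an interval, and let $D\subset J\times\R^d$ be open. We say that $\cP u\le f$ on $D$ if $\cP\phi(z)\le f(z)$ whenever $z\in D$, $\phi\in C_b^{1,2}$, $\phi\ge u$ on the strip, and $\phi(z)=u(z)$. Supersolutions are lower semicontinuous and are defined symmetrically. We use three standard facts (see \cite{BI,CIL}).

\begin{enumerate}
\item[(F1)] These notions are local in $t$. If $\alpha=2$ they are also local in $x$, and boundedness plays no role. If $\alpha<2$, the integrals in $\cP^\pm$ may be evaluated on the test function in a ball around the contact point, and on $u$ itself outside that ball.
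\item[(F2)] Finite minima of supersolutions are supersolutions. For smooth $E$ we have $\cP(v+E)\ge\cP v+\cP^+E$ and $\cP(u-E)\le\cP u-\cP^+E$, and the same holds with $\cP^+$ in place of $\cP$. If $\cP^+w\le0$ at every point of $D$ where $w>0$, then $\cP^+(w_+)\le0$ on $D$.
\item[(F3)] Let $w$ be USC and bounded above on $(t_0,t_1]\times\R^d$. If $\cP^+w\le0$ on an open subset $D$ of this strip and $w\le0$ on the rest of the strip, then $w\le0$. (Subtract $\eps[(1+|x|^2)^{\alpha/4}+C(t_1-t)+(t-t_0)^{-1}]$ and examine a positive maximum.)
\end{enumerate}

The upper and lower Perron solutions of \eqref{eq:pde} are
\begin{align*}
\overline Hg&=\inf\{v:\ \cP v\ge\ell\hbox{ on }O,\ v\ge g\hbox{ on }O^c\},\\
\underline Hg&=\sup\{u:\ \cP u\le\ell\hbox{ on }O,\ u\le g\hbox{ on }O^c\},
\end{align*}
where $u$ and $v$ are bounded and semicontinuous on $\R^{1+d}$. Assumption \ref{ass} and (F3) give $\underline Hg\le\overline Hg$.

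\begin{definition}
A point $z_0\in\partial O$ is regular if, for every bounded continuous $g$, both $\underline Hg(z)$ and $\overline Hg(z)$ tend to $g(z_0)$ as $O\ni z\to z_0$.
\end{definition}

\subsection{Main result}\label{sec:main}

Translate coordinates so that the boundary point under study is the origin. Fix times $1\ge s_1>s_2>\cdots$ with $s_{j+1}\le s_j/2$.

\begin{definition}\label{d:P}
Let $a>0$ and $j\ge2$. A function $v$ is $(j,a)$-admissible if it is bounded, continuous and nonnegative on $(-\infty,s_{j-1}]\times\R^d$, and
$$\cP v\ge0\ \hbox{ for } t<s_{j-1},\qquad v\ge a\ \hbox{ on } O^c\cap\big([s_{j+1},s_{j-1}]\times\R^d\big).$$
We set $P_j(a)=\inf\{v(0):v\hbox{ is $(j,a)$-admissible}\}$, and define $\tilde P_j(a)$ in the same way from $\tilde I$.
\end{definition}

The number $P_j(a)\in[0,a]$ depends on $O$ only through one time slab, which does not contain the origin. It is the analytic form of the value of a game that pays $a$ if $(t,X_t)$ visits $O^c$ during that slab. Only Definition \ref{d:P} is used below.

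\begin{theorem}\label{t:main}
There is a universal constant $A$ with the following property. Let Assumption \ref{ass} hold and let $0\in\partial O$. If $\alpha=2$, assume in addition that
\begin{equation}\label{eq:ratio}
s_j/s_{j+1}\ge(\log j)^A\quad\hbox{for all large } j.
\end{equation}
\begin{enumerate}
\item If $\sum_jP_j(a)=\infty$ for every $a>0$, then $\liminf_{O\ni z\to0}\underline Hg(z)\ge g(0)$ for every $g$.
\item If $\sum_jP_j(a)<\infty$ for some $a>0$, then $\liminf_{O\ni z\to0}\overline Hg(z)<g(0)$ for some $g\in C_b^{1,2}$.
\end{enumerate}
Consequently, the origin is regular if and only if
\begin{equation}\label{eq:W}
\sum_jP_j(a)=\sum_j\tilde P_j(a)=\infty\quad\hbox{for every } a>0.
\end{equation}
\end{theorem}

One may always take $s_j=2^{-j}$ if $\alpha<2$, and $s_j=1/j!$ if $\alpha=2$. Condition \eqref{eq:W} does not involve $\ell$. It simplifies in the usual special cases.
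\begin{itemize}
\item If $I$ is positively homogeneous, then $P_j(a)=aP_j(1)$, so one height is enough.
\item If two operators differ by at most a constant $M$, their terms differ by at most $Ms_{j-1}$: add $M(s_{j-1}-t)$ to an admissible function and truncate at $a$. So bounded running costs $f^{\xi\zeta}$ can be dropped.
\item If $I$ is convex, then $\tilde I\le I$ and $\tilde P_j\le P_j$, so only the second series matters.
\end{itemize}

Condition \eqref{eq:ratio} can be neither removed nor weakened to an arbitrary power of $\log j$.

\begin{theorem}\label{t:sharp}
Let $I=I_0$ be the operator \eqref{eq:med}, and let $0<\theta<1/2$. There is a bounded open set $O\subset\R^{1+2}$ for which $0\in\partial O$ is regular, although $\sum_jP_j(a)=\sum_j\tilde P_j(a)<\infty$ for every $a>0$ and every sequence with $2\le s_j/s_{j+1}\le(\log j)^\theta$ for all large $j$.
\end{theorem}

\section{The characterization of regular points}\label{sec:proof}

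In this section we prove Theorem \ref{t:main}. We first reduce it to one family of boundary data, then prove the Harnack inequality for pairs, and finally use that inequality in both directions.

\subsection{The data that detect a loss of the boundary condition}

There is a function $\Psi\in C_b^{1,2}$ with $\Psi(0)=0$, with a positive lower bound outside each neighborhood of $0$, and with $\cP^-\Psi\le-1$ on $O$. For $\alpha=2$, take $e^{M|x|^2}-1+t^2$ with $M$ large, truncated smoothly away from $\bar O$. For $\alpha<2$, take $|z|^2/(1+|z|^2)+M\chi(x/R)$, where $\bar O\subset\R\times B_{R/4}$ and $M$ is large; this works because $\cM^-[\chi(\cdot/R)]$ has a positive lower bound on $B_{R/4}$.

For $N\ge\|\ell\|_\infty$, put $g_N=-N\Psi$. Let $\cV_N$ be the family of bounded \emph{continuous} functions $V$ on $\R^{1+d}$ with $\cP V\ge\ell$ on $O$ and $V\ge g_N$ on $O^c$. Define
$$U_N=\inf\{V:V\in\cV_N\}.$$
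Families of barriers play a similar role for the $p$-parabolic equation \cite{BBGP}.

\begin{lemma}\label{l:red}
$U_N$ is bounded and USC, $\cP U_N\le\ell$ on $O$, and $U_N\le g_N\le0$, with $U_N=g_N$ on $O^c$. Moreover:
\begin{enumerate}
\item if $\lim_{z\to0}U_N(z)=0$ for every $N$, then the conclusion of Theorem \ref{t:main}(1) holds;
\item if $\liminf_{z\to0}U_N(z)<0$, then the conclusion of Theorem \ref{t:main}(2) holds with $g=g_N$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $O$ we have $\cP g_N\ge-N\cP^-\Psi\ge\ell$, so $g_N\in\cV_N$. If $O\subset\{t<T\}$, then (F3) gives $V\ge\inf g_N-\|\ell\|_\infty(T-t)$ on $O$ for all $V\in\cV_N$. Lemma \ref{l:perron} in the appendix now gives the first assertions.

Given $g$ and $\eps>0$, we have $g(0)-\eps+g_N\le g$ for large $N$. Then $g(0)-\eps+U_N\le\underline Hg$, which proves item 1. For item 2, note that $\overline Hg_N\le U_N$. Note also that a point close to $0$ at which $U_N$ is below a fixed negative number must lie in $O$.
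\end{proof}

\subsection{A Harnack inequality for pairs}

We start from the two halves of the ordinary Harnack inequality. For $\alpha<2$, let $\omega(x)=(1+|x|^2)^{-(d+\alpha)/2}$.

\begin{lemma}\label{l:halves}
Let $v\ge0$ be bounded and continuous, with $\cP^-v\ge0$ on $(-2,2)\times\R^d$. Let $h$ be USC, with $0\le h\le v$ and $\cP^+h\le0$ on $(1,2)\times\R^d$. Define
\begin{align*}
W(x)&=\int_1^2\!\!\int_{\R^d}v(t,y)\,\omega(y-x)\,dy\,dt, & t_*&=1, &&\hbox{if }\alpha<2,\\
W(x)&=\|v\|_{L^{\eps_0}((6/5,\,3/2)\times B_1(x))}, & t_*&=9/8, &&\hbox{if }\alpha=2,
\end{align*}
where $\eps_0>0$ is universal. Then, for every $x$,
$$h(5/4,x)\le CW(x)\qquad\hbox{and}\qquad W(x)\le C\inf_{[-1,t_*]\times\bar B_1(x)}v .$$
In particular, $\inf_{(1,2)\times B_1}v\le Cv(0)$.
\end{lemma}

For $\alpha=2$, these are the local maximum principle and the weak Harnack inequality of Krylov and Safonov, in their viscosity form and with time reversed \cite{LWang,IS,KST}. The local maximum principle extends from continuous to USC functions by sup-convolution. For $\alpha<2$ the estimates are also of a known type, and Appendix \ref{sec:nonlocal} gives a direct proof.

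When $\alpha=2$, we shall use the functions
\begin{equation}\label{eq:Phi}
\Phi_T(t,x)=\exp\Big(\frac{\eps_1|x|^2}{t+T}+B\,\frac{T-t}{T}\Big),\qquad -T/2\le t\le T\le1,
\end{equation}
where $\eps_1=1/(8\Lambda)$ and $B=d/2+2\eps_1\beta^2$. They satisfy $\cP^+\Phi_T\ge0$, because
$$\frac{\cM^+\Phi_T}{\Phi_T}\le\frac{4\Lambda\eps_1^2|x|^2}{(t+T)^2}+\frac{2d\Lambda\eps_1}{t+T}+\frac{2\beta\eps_1|x|}{t+T}\le\frac{\eps_1|x|^2}{(t+T)^2}+\frac BT=-\frac{\partial_t\Phi_T}{\Phi_T}.$$

\begin{proposition}\label{p:pair}
There is a universal constant $A$ such that the following holds. Let $0<2s\le S\le1$ and $\tau<s$. Let $v$ be continuous on $(-\infty,S)\times\R^d$ and let $h$ be USC on $(\tau,S)\times\R^d$, both with values in $[0,1]$. Assume that
$$\cP^-v\ge0,\qquad\cP^+h\le0,\qquad h\le v\ \hbox{ for } s<t<S,$$
and let $q\in(0,1]$ satisfy $\inf_{Q_s}v\le q$. Then there is a smooth function $G\ge0$ on $[-s/2,s]\times\R^d$, with bounded derivatives of all orders $\ge 0$ if $\alpha<2$, such that
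$$\cP^+G\ge0,\qquad h\le G\ \hbox{ for }\max\{\tau,-s/2\}<t\le s,\qquad G\le Cq^{1-\eta}\ \hbox{ on } Q_s\cap\{t\ge0\}.$$
Here $\eta=0$ if $\alpha<2$, and $\eta=\min\{1,C(s/S)^{1/A}\}$ if $\alpha=2$.
\end{proposition}

\begin{proof}
\emph{The case $\alpha<2$.} Rescale so that $s=1$, and let $W$ be as in Lemma \ref{l:halves}. The derivatives of $\omega$ are bounded by multiples of $\omega$, and $\omega*\omega\le C\omega$. Splitting the integral at $|y|=1$ therefore gives $L\omega\le C\omega$ for every $L$ in our class. Since $W$ is the convolution of $\omega$ with a bounded nonnegative function, $\cM^+W\le CW$. Thus, for a large universal $C$, the function
$$G(t,x)=Ce^{C(5/4-t)}W(x)$$
satisfies $\cP^+G\ge0$ and dominates $h$ at time $5/4$. By (F3) it dominates $h$ at all earlier times. On $\bar B_1$ we have $W\le CW(0)\le Cq$.

\smallskip
\emph{The case $\alpha=2$.} We first prove the Gaussian bound
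\begin{equation}\label{eq:gauss}
h(t,x)\le C_1q\,e^{C_1|x|^2/t}\qquad\hbox{for } 5s/4\le t\le5S/8 .
\end{equation}
Write $t=5\sigma/4$ with $s\le\sigma\le S/2$, and rescale so that $\sigma=1$. Then $\inf_{Q_1}v\le q$. Let $m$ be the infimum of $v$ on $[-1,9/8]\times\bar B_1(x)$. Lemma \ref{l:halves} gives $h(5/4,x)\le Cm$.

Consider $\psi(t,y)=\exp(-M|y-x|^2/\vartheta)$, where $\vartheta=9/8-t$. We have
$$\frac{\cP^-\psi}{\psi}\le\frac{(M-4\kappa M^2)|y-x|^2}{\vartheta^2}+\frac{2d\Lambda M+2\beta M|y-x|}{\vartheta}.$$
If $M$ is a large universal constant, the right side is nonpositive for $|y-x|\ge1$ and $0<\vartheta\le3$. Also $\psi\le1$, and $\psi\to0$ away from $x$ as $t\uparrow9/8$. By (F3), $v\ge m\psi$ for $-1\le t<9/8$. On $Q_1$ we have $\vartheta\ge1/8$, so $q\ge m\,e^{-8M(|x|+1)^2}$. This proves \eqref{eq:gauss}.

The constant $C_1$ is too large for \eqref{eq:gauss} to be propagated down to time zero. We therefore use only a small power of it at each scale. Let $n=\lfloor\log_8(S/2s)\rfloor$ and $T_k=\frac54\,8^{n-k}s$ for $0\le k\le n$. Each $T_k$ lies in the range of \eqref{eq:gauss}. We claim that
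\begin{equation}\label{eq:iter}
h(T_k,x)\le A_k\exp\Big(\frac{\eps_1|x|^2}{2T_k}\Big),\qquad\hbox{where } A_0=1,\quad A_{k+1}=C_2A_k^{1-\delta}q^\delta,
\end{equation}
with $\delta=\min\{1/2,\eps_1/(4C_1)\}$ and a universal $C_2\ge1$. For $k=0$ this holds because $h\le1$. If it holds for some $k$, then (F3) gives $h\le A_k\Phi_{T_k}$ at earlier times. In particular, if $k<n$,
$$h(T_{k+1},x)\le A_ke^B\exp\Big(\frac{\eps_1|x|^2}{9T_{k+1}}\Big).$$
Multiply the $(1-\delta)$th power of this inequality by the $\delta$th power of \eqref{eq:gauss}. Since $\frac19+\frac14<\frac12$, we obtain \eqref{eq:iter} for $k+1$.

Solving the recursion gives $A_n\le C_2^{1/\delta}q^{1-(1-\delta)^n}$. Define $A$ by $8^{-1/A}=1-\delta$, so that $(1-\delta)^n\le C(s/S)^{1/A}$. The function $G=A_n\Phi_{T_n}$ has all the required properties.
\end{proof}

Let $\eta_j$ be the exponent $\eta$ for $(s,S)=(s_{j+1},s_j)$. Under the hypotheses of Theorem \ref{t:main}, $\eta_j\le C/\log j$ for large $j$. By separating the cases $q\ge j^{-4}$ and $q<j^{-4}$, we get
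\begin{equation}\label{eq:sum}
q^{1-\eta_j}\le Cq+j^{-2}\qquad\hbox{for all } q\in(0,1]\hbox{ and all large } j.
\end{equation}
This is the only use of \eqref{eq:ratio}. In the next two subsections we write $r_j=s_j^{1/\alpha}$ and $Q^j=Q_{s_j}$.

\subsection{Sufficiency}

\begin{proposition}\label{p:suff}
If $\liminf_{z\to0}U_N(z)<0$ for some $N$, then $\sum_jP_j(a)<\infty$ for some $a>0$.
\end{proposition}

\begin{proof}
The numbers $m_j=\inf_{Q^j}U_N$ increase to a negative limit, which we write as $-2a$. Choose $J$ so that $g_N\ge-a$ on $Q^J$. Put
$$\delta_J=m_J-\inf_{\R^{1+d}}U_N,\qquad\delta_k=m_k-m_{k-1}\quad(k>J).$$
These numbers are nonnegative and summable. We shall build an admissible function for each $j>J$ and bound it in terms of the $\delta_k$.

Fix $j>J$. For $J\le k<j$ and $t\le s_{j-1}$, define
$$e_k=\chi(x/r_k)+C_0\frac{s_{j-1}-t}{s_k},\qquad E=a\,e_J+\sum_{k=J}^{j-1}\delta_ke_k+\|\ell\|_\infty(s_{j-1}-t).$$
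By \eqref{eq:chi}, $\cP^+e_k\ge0$, and hence $\cP^+E\ge\|\ell\|_\infty$. Also $e_k\ge0$, and $e_k\ge1$ outside $Q^k$. Choose $V\in\cV_N$ with $\inf_{Q^{j+2}}V\le m_{j+2}+2^{-j}$. Since
$$V\ge U_N\ge m_{j-1}-\sum_{k=J}^{j-1}\delta_k\mathbf 1_{(Q^k)^c},$$
we have $V-m_{j-1}+E\ge ae_J\ge0$ for $t\le s_{j-1}$. Set
$$v=\min\{V-m_{j-1}+E,\ a\}.$$
Outside $Q^J$ we have $v=a$, because $e_J\ge1$ there. On $O^c\cap Q^J$ we also have $v=a$, because $V-m_{j-1}\ge-a+2a$. Hence every point with $v<a$ lies in $O$, and $\cP v\ge0$ there by (F2). At a point with $v=a$, a test function touching from below has a global maximum, so $\cP v\ge0$ there too. Thus $v$ is $(j,a)$-admissible.

On $Q^{j+2}$ we have $\chi(x/r_k)=0$ for all $k<j$, so $e_k\le C2^{k-j}$. Therefore
$$\inf_{Q^{j+2}}v\le\rho_j:=m_{j+2}-m_{j-1}+C\sum_{k=J}^{j-1}2^{k-j}\delta_k+C'2^{-j},$$
where $C'>0$ does not depend on $j$. The sequence $(\rho_j)$ is summable.

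It remains to pass from this infimum to a value at the origin. Let $R$ be the pointwise infimum of all $(j,a)$-admissible functions. Then $R(0)=P_j(a)$ and $0\le R\le v$. By Lemma \ref{l:perron}, $R$ is USC and $\cP^+R\le\cP R\le0$ for $t<s_{j+1}$. Apply Proposition \ref{p:pair} to $R/a$ and $v/a$, with $(s,S)=(s_{j+2},s_{j+1})$ and $\tau=-1$. This gives
$$P_j(a)\le Ca\,\min\{1,\rho_j/a\}^{1-\eta_{j+1}},$$
which is summable by \eqref{eq:sum}.
\end{proof}

\subsection{Necessity}

Here we cannot add the potentials of the slabs. Instead, we pass from each potential to the next during the time in which their slabs overlap, and we add only the errors made in doing so.

\begin{proposition}\label{p:nec}
If $\sum_jP_j(a)<\infty$ for some $a>0$, then $\liminf_{z\to0}U_N(z)\le-a/2$ for some $N$.
\end{proposition}

\begin{proof}
Put $q_j=\min\{1,P_j(a)/a+2^{-j}\}$. Choose $(j,a)$-admissible functions $v_j\le a$ with $v_j(0)\le aq_j$. By \eqref{eq:sum}, $\sum_jq_j^{1-\eta_j}<\infty$. Let $J$ be a large integer, to be fixed below. Take $N$ so large that $g_N\le-a$ for $t\ge s_J$, and set
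$$w=U_N+a-\|\ell\|_\infty(s_J-t)\qquad\hbox{for } 0<t\le s_J .$$
Then $w\le a$, $\cP w\le0$ on $O\cap\{t<s_J\}$, and $w\le0$ at time $s_J$.

We construct smooth functions $\Gamma_j\ge0$ on $[0,s_j]\times\R^d$, for $j\ge J$, such that $\cP^+\Gamma_j\ge0$ and
\begin{equation}\label{eq:ind}
w\le v_j+\Gamma_j\ \hbox{ for } s_{j+1}<t<s_j,\qquad
\Gamma_j\le Ca\sum_{k=J}^{j-1}q_k^{1-\eta_k}\ \hbox{ on } Q^j\cap\{t\ge0\}.
\end{equation}

For $s_{J+1}<t<s_J$, a point with $w>v_J$ must lie in $O$, since $v_J\ge a\ge w$ on $O^c$. By Assumption \ref{ass}(2), $\cP^+(w-v_J)\le0$ at such points. So (F3) gives $w\le v_J$ on this strip, and we take $\Gamma_J=0$.

Suppose that $\Gamma_j$ has been constructed, and consider
$$h=(w-v_{j+1}-\Gamma_j)_+\qquad\hbox{on } (s_{j+2},s_j)\times\R^d .$$
On this whole strip, $v_{j+1}$ is a supersolution and $v_{j+1}\ge a$ on $O^c$. Hence $\{h>0\}\subset O$, and Assumption \ref{ass}(2) and (F2) give $\cP^+h\le0$. Clearly $0\le h\le a$. By \eqref{eq:ind},
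$$h\le v_j\qquad\hbox{for } s_{j+1}<t<s_j .$$
Apply Proposition \ref{p:pair} to $h/a$ and $v_j/a$, with $(\tau,s,S)=(s_{j+2},s_{j+1},s_j)$ and $q=q_j$, and call the resulting function $G_j$. Then $h\le aG_j$ for $s_{j+2}<t\le s_{j+1}$. The function $\Gamma_{j+1}=\Gamma_j+aG_j$ satisfies $\cP^+\Gamma_{j+1}\ge0$, because $\cM^+$ is subadditive, and it satisfies \eqref{eq:ind} with $j+1$ in place of $j$. This completes the construction.

By the last assertion of Lemma \ref{l:halves}, applied at scale $s_{j+1}$, there is a point $z_j\in(s_{j+1},2s_{j+1})\times B_{r_{j+1}}$ with $v_j(z_j)\le Caq_j$. Then $z_j\to0$, and \eqref{eq:ind} gives
$$U_N(z_j)+a\le\|\ell\|_\infty s_J+Ca\sum_{k\ge J}q_k^{1-\eta_k}\qquad\hbox{for all } j\ge J.$$
The constant $C$ is universal, so the right side does not depend on $N$. It is at most $a/2$ when $J$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
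Item 1 follows from Proposition \ref{p:suff} and Lemma \ref{l:red}(1). Item 2 follows from Proposition \ref{p:nec} and Lemma \ref{l:red}(2). The substitution $u\mapsto-u$ replaces $(I,\ell,g)$ by $(\tilde I,-\ell,-g)$ and exchanges the two Perron solutions. Applying both items to $I$ and to $\tilde I$, and recalling that $\underline Hg\le\overline Hg$, we obtain \eqref{eq:W}.
\end{proof}

\section{Applications and sharpness}\label{sec:app}

\subsection{Solvability and explicit tests}

We first answer the question of solvability. As usual for a backward equation, no condition is imposed at time zero.

\begin{corollary}\label{c:solv}
Let $O\subset\{t>0\}$. Problem \eqref{eq:pde} has a bounded continuous solution on $(0,\infty)\times\R^d$ for every $g$ if and only if \eqref{eq:W} holds at every $(t_0,x_0)\in\partial O$ with $t_0>0$. The solution is unique.
\end{corollary}

\begin{proof}
Comparison on $\{t>0\}$, and hence uniqueness, follows from Assumption \ref{ass}(2) and (F3). Suppose that \eqref{eq:W} holds at all these points. The upper envelope of $\underline Hg$ is a subsolution, and the lower envelope of $\overline Hg$ is a supersolution. By Theorem \ref{t:main}, both take the value $g$ continuously at every point of $O^c\cap\{t>0\}$. Perron's method \cite{CIL,BCI} then gives a continuous solution.

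Conversely, fix such a boundary point and define $g_N$ relative to it. The solution with data $g_N$ lies below every member of $\cV_N$, so $U_N$ tends to $0$ at that point. By Proposition \ref{p:nec}, $\sum_jP_j(a)=\infty$ for every $a$. The same argument applies to $\tilde I$.
\end{proof}

For nonlocal equations the terms are often easy to estimate. Item 2 below extends Khintchine's test for stable processes \cite{Khi} to all the operators considered here.

\begin{corollary}\label{c:tests}
Let $\alpha<2$ and $0\in\partial O$.
\begin{enumerate}
\item The origin is regular if $\displaystyle\iint_{O^c\cap\{0<t<1\}}\frac{dx\,dt}{(t^{1/\alpha}+|x|)^{d+\alpha}}=\infty$.
\item Let $O=\{0<t<1,\ |x|<\varphi(t)\}$, where $\varphi:(0,1]\to(0,1]$ is continuous and nondecreasing. Then the origin is regular if and only if $\int_0^1\varphi(t)^{-\alpha}dt=\infty$.
\end{enumerate}
\end{corollary}

\begin{proof}
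Take $s_j=2^{-j}$. Lemma \ref{l:halves} at scale $s_{j+1}$ shows that $P_j(a)$ and $\tilde P_j(a)$ are at least $ca$ times the part of the integral in item 1 over $s_{j+1}<t<s_j$. This proves item 1.

In item 2, that integral is at least $c\int_0^1\min\{t^{-1},\varphi(t)^{-\alpha}\}dt$. Suppose that $\int\varphi^{-\alpha}=\infty$. If $\varphi(t)^\alpha>t$ for all small $t$, the lower bound is infinite. Otherwise $\varphi(t_n)^\alpha\le t_n$ along a sequence $t_n\to0$, each interval $[t_n/2,t_n]$ contributes at least $1/2$, and the lower bound is again infinite.

Suppose instead that $\int\varphi^{-\alpha}<\infty$. With $r=\varphi(s_{j+1})$, the function
$$a\min\{1,\ \chi(x/r)+C_0r^{-\alpha}(s_{j-1}-t)\}$$
is $(j,a)$-admissible. So $P_j(a)\le C_0as_{j-1}\varphi(s_{j+1})^{-\alpha}$, which is summable.
\end{proof}

As an example, consider the HJB equation of \cite[Section 4]{HSW} with a linear gradient term:
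$$-\partial_tu-|\nabla u|+(-\Delta)^{\alpha/2}u+1=0\quad\hbox{on } (0,T)\times D,\qquad1\le\alpha<2 .$$
This includes the critical case $\alpha=1$. Corollary \ref{c:solv} characterizes the bounded open sets $D$ on which the equation is solvable for all data. By Corollary \ref{c:tests}(1), they include every $D$ with $\int_{B_1(x_0)\setminus D}|x-x_0|^{-d}dx=\infty$ for all $x_0\in\partial D$. This is much weaker than an exterior cone condition.

\subsection{Narrow slabs fail for second order equations}

We now turn the example of Section \ref{sec:example} into a domain. Let $I=I_0$, so that $\kappa=1$, $\Lambda=7$ and $\beta=0$. Let $p(t,y)=(4\pi t)^{-1/2}e^{-y^2/4t}$ be the one-dimensional heat kernel. For $i=1,2$ and positive parameters $b,T_i,\delta_i$, define
$$K_i=\{t=T_i,\ 2bT_i\le x_i\le2bT_i+\delta_i\},\qquad u_i(t,x)=\int_{2bT_i}^{2bT_i+\delta_i}p(T_i-t,x_i-y)\,dy .$$
Since $u_i$ depends on only one space variable, $\cP u_i=0$ for $t<T_i$.

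\begin{lemma}\label{l:two}
There are absolute constants $T_1\ge2$, $b_0\ge1$ and $c>0$ with the following property. Suppose that $b\ge b_0$, $T_2\ge T_1$, $\delta_i\le1/b$ and $u_1(0)=u_2(0)=q$. Let $v\ge0$ be bounded and continuous for $t\le T_2$, with $\cP v\ge0$ for $t<T_2$ and $v\ge1$ on $K_1\cup K_2$. Then $v(0)\ge c\,e^{b^2/2}q$.
\end{lemma}

\begin{proof}
Approximating the indicator of $K_i$ from below and using (F3), we get $v\ge u_i$ for $t<T_i$. Fix $M$ with $\eps_1M^2/2\ge M+1$, where $\eps_1$ is as in \eqref{eq:Phi}. Then fix $T_1$ with $2(T_1-1)\ge(M+4)^2$.

Write $y=2b'T_i$ in the integral defining $u_i$, so that $0\le b'-b\le1/b$. For $|x|\le Mb$,
$$\frac{p(T_i-1,x_i-y)}{p(T_i,y)}=\sqrt{\frac{T_i}{T_i-1}}\,\exp\Big(b'x_i-b'^2-\frac{(x_i-2b')^2}{4(T_i-1)}\Big)\ge c\,e^{bx_i-3b^2/2}.$$
Hence, with $\phi_0$ as in \eqref{eq:phi},
$$v(1,x)\ge\sqrt{u_1u_2}\,(1,x)\ge c\,q\,e^{b^2/2}\phi_0(1,x)\qquad\hbox{for } |x|\le Mb .$$
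For $|x|\ge Mb$, the choice of $M$ gives $\phi_0(1,x)\le e^{b|x|}\le e^{-b^2}\Phi_1(1,x)$. So the function
$$c\,q\,e^{b^2/2}\big(\phi_0-e^{-b^2}\Phi_1\big)$$
lies below $v$ at time $1$. It is bounded above for $-1/2\le t\le1$, and it is a subsolution by (F2). By (F3) it lies below $v$ at the origin, where its value is $c\,q\,e^{b^2/2}(1-e^{B-b^2})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sharp}]
Since $I_0$ is odd and homogeneous, $\tilde P_j(a)=P_j(a)=aP_j(1)$. Fix $\theta'\in(2\theta,1)$, and take $T_1$ from Lemma \ref{l:two}. For large $n$, put
$$T_2=(\log n)^{\theta'},\qquad b^2=b_n^2=\tfrac12(\log n)^{1-\theta'},\qquad q_n=\frac1{n(\log n)^2}.$$
If $\delta_i=1/b$, then $u_i(0)\ge c\,b^{-1}T_i^{-1/2}e^{-b^2T_i}\ge c\,(n\log n)^{-1/2}>q_n$. By continuity we can choose $\delta_i\le1/b$ with $u_1(0)=u_2(0)=q_n$. Let $K_i^n$ be the image of $K_i$ under $(t,x)\mapsto(t/n!,\,x/\sqrt{n!})$. For a large $n_0$, define
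$$O=\big((0,1)\times B_1\big)\setminus\bigcup_{n\ge n_0}(K_1^n\cup K_2^n).$$
The strips $K_i^n$ accumulate only at time zero. So $O$ is open, and $0\in\partial O$.

First take $s_j=1/j!$. The $n$th slab contains both $K_1^n$ and $K_2^n$. By Lemma \ref{l:two} and scaling, $P_n(1)\ge c\,e^{b_n^2/2}q_n\ge1/n$ for large $n$. By Theorem \ref{t:main}, the origin is regular.

Now take a sequence with $2\le s_j/s_{j+1}\le(\log j)^\theta$ for large $j$. Suppose that $j$ is large and that the $j$th slab meets $K_i^n$. Then $n$ is large and $2^{2-j}\ge s_{j-1}\ge1/n!$, so $\log j\le2\log n$. Hence $s_{j-1}/s_{j+1}\le(2\log n)^{2\theta}$. The time of $K_i^n$ differs from that of any other strip by a factor of at least $(\log n)^{\theta'}/T_1$. So this slab meets no other strip.

Let $\mathfrak u$ be the heat potential of a smooth nonnegative source that depends only on $(t,x_i)$ and is concentrated just after the time of $K_i^n$. It is bounded and satisfies $\cP\mathfrak u\ge0$. The source can be chosen so that $\mathfrak u\ge1$ on $K_i^n$ and $\mathfrak u(0)\le2q_n$. Then
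$$\min\{1,\ \mathfrak u+\chi(x)+C_0(s_{j-1}-t)\}$$
is $(j,1)$-admissible, and so $P_j(1)\le2q_n+C_0s_{j-1}$. If the slab meets no strip, omitting $\mathfrak u$ gives $P_j(1)\le C_0s_{j-1}$. Each strip lies in at most three slabs, and $\sum_nq_n<\infty$. Therefore $\sum_jP_j(1)<\infty$.
\end{proof}

\section{Summary}

Theorem \ref{t:main} decides, by the series test \eqref{eq:W}, whether a uniformly parabolic Bellman--Isaacs equation keeps its boundary condition at a given point of an arbitrary space-time domain. Corollary \ref{c:solv} turns this into an exact condition for solvability. Nonlocal equations satisfy the test on dyadic slabs. For second order equations, Theorems \ref{t:main} and \ref{t:sharp} together show that a power of $\log j$ is the correct ratio between consecutive times; we have not determined the best power.

The proof relies on uniform ellipticity and on a Lipschitz dependence on the gradient. It does not cover degenerate Feller generators, drifts when $\alpha<1$, or the superlinear terms $|\nabla u|^\gamma$, $\gamma>1$, that are also considered in \cite{HSW}. It would be interesting to know whether a test of the form \eqref{eq:W} persists for $1<\gamma\le\alpha$.

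\appendix
\section{Appendix}

\subsection{Infima of continuous supersolutions}

The following is a version of the standard step in Perron's method.

\begin{lemma}\label{l:perron}
Let $T\le\infty$, let $D\subset D'$ be open subsets of $\{t<T\}$, and let $f$ be continuous. Let $\cV$ be a nonempty family of bounded continuous functions on $\{t\le T\}$, uniformly bounded below, with $\cP V\ge f$ on $D'$ for all $V\in\cV$. Assume that $\cV$ is closed under finite minima. Assume also that it contains every continuous supersolution on $D'$ that agrees with one of its members outside a compact subset of $D$. Then $U=\inf\cV$ is USC, and $\cP U\le f$ on $D$.
\end{lemma}

The lemma applies to $\cV_N$ with $D=D'=O$. It applies to the $(j,a)$-admissible functions with $D=\{t<s_{j+1}\}$ and $D'=\{t<s_{j-1}\}$; here a modified function stays nonnegative by (F3).

\begin{proof}
An infimum of continuous functions is USC. Suppose that $\phi\ge U$, $\phi(z)=U(z)$ and $\cP\phi(z)>f(z)$ for some $z\in D$. Fix $V_0\in\cV$. Add to $\phi$ a small function that vanishes at $z$ and is positive elsewhere. Then add a function that vanishes on a very large ball around $z$, increases slowly, and is large at infinity. We obtain $\psi\in C_b^{1,2}$ such that $\psi(z)=U(z)$, $\psi>U$ elsewhere, $\psi\ge V_0+1$ outside a compact set, and $\cP\psi>f$ on a closed ball $\bar{\mathcal B}\subset D$ centered at $z$.

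By compactness and closure under minima, there are $V\in\cV$ and $\delta\in(0,1)$ such that $V<\psi-\delta$ outside $\mathcal B$. Then $\min\{V,\psi-\delta\}$ belongs to $\cV$ and is smaller than $U$ at $z$, a contradiction.
\end{proof}

\subsection{Proof of Lemma \ref{l:halves} for $\alpha<2$}\label{sec:nonlocal}

The two arguments below adapt barrier methods from \cite{Sil,CS11,CD16}. By translation we may assume that $x=0$. The function $\mu(t)=\int v(t,y)\omega(y)\,dy$ is bounded and continuous, and $W(0)=\int_1^2\mu$.

\medskip\noindent\emph{The lower bound for $v$.}
Take $\phi\in C_c^\infty(B_2)$ with $0\le\phi\le1$ and $\phi=1$ on $\bar B_1$. The function $\cM^-\phi$ is continuous, and it is positive where $\phi=0$. Hence $\cM^-\phi+M\phi\ge c_1$ on $\bar B_2$ for some universal $M,c_1>0$. Choose $c_2>0$ so small that $c_2\int\phi\,\omega\le c_1$, and $2\kappa|y-x|^{-d-\alpha}\ge c_2\omega(y)$ for $x\in B_2$. Set
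$$m(t)=\frac{c_2}2\int_t^2e^{-M(t'-t)}\mu(t')\,dt',\qquad\hbox{so that}\quad-m'=\frac{c_2}2\mu-Mm .$$
We claim that $v\ge m\phi$ for $-2<t<2$, which gives the required bound.

If not, then for small $\eps>0$ the function $v-m\phi+\eps/(t+2)$ has a negative minimum at a point $(t,x)\in(-2,2)\times B_2$. At time $t$, let $F\ge0$ be this function minus its minimum, so that $F\ge v-m\phi$. Use (F1), and let the radius of the ball tend to zero. At $(t,x)$ we obtain
$$-m'\phi>m\,\cM^-\phi+c_2\int F\omega\ge m\,\cM^-\phi+c_2\mu-c_1m\ge c_2\mu-Mm\phi .$$
This contradicts $-m'\phi=\frac{c_2}2\mu\phi-Mm\phi$.

\medskip\noindent\emph{The upper bound for $h$.}
Let $\nu=d+\alpha$. On $(1,2)\times B_1$, define
$$D(t,x)=(1-|x|^2)(2-t)^{1/\alpha},\qquad Z(t,x)=\Big(\eps+C_3\int_t^2\mu\Big)D(t,x)^{-\nu}.$$
We claim that $h\le Z+\eps/(t-1)$ for a suitable universal $C_3$ and every $\eps>0$. Evaluating at $(5/4,0)$ and letting $\eps\to0$ then gives the required bound.

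The right side of the claimed inequality tends to infinity at the whole boundary of $(1,2)\times B_1$. So if the claim fails, $h-Z-\eps/(t-1)$ has a positive maximum at an interior point $(t,x)$. In what follows, $D$, $Z$ and $\mu$ are evaluated at that point, where $h>Z$.

Let $\rho=\vartheta D$, with $\vartheta\le1/8$ to be chosen. On $B_\rho(x)$, the first and second space derivatives of the barrier are bounded by $CZ/D$ and $CZ/D^2$. For $|y|\ge\rho$ we have $|y|^{-\nu}\le C\rho^{-\nu}\omega(x\pm y)$. By (F1) and $h\le v$,
$$-\partial_tZ<C\beta\frac ZD+C\frac Z{D^2}\rho^{2-\alpha}+C\rho^{-\nu}\mu-cZ\rho^{-\alpha}.$$
On the other hand, $D^\alpha\le2-t$, so
$$-\partial_tZ=C_3\mu D^{-\nu}-\frac{\nu Z}{\alpha(2-t)}\ge C_3\mu D^{-\nu}-CZD^{-\alpha}.$$
Finally, $\beta/D\le\beta D^{-\alpha}$, because $D\le1$ and either $\beta=0$ or $\alpha\ge1$. Combining these inequalities gives
$$C_3\mu D^{-\nu}<C\vartheta^{-\nu}\mu D^{-\nu}+(C-c\vartheta^{-\alpha})ZD^{-\alpha}.$$
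This is false if we first choose $\vartheta$ with $c\vartheta^{-\alpha}\ge C$, and then $C_3=C\vartheta^{-\nu}$. \qed

\end{document}
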